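# Stability of symplectomorphism groups and of spaces of ball packings on four-manifolds with b⁺ = 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pinsonnault proved that the homotopy type of the symplectomorphism group of a one-point blow-up of a rational ruled surface is constant on chambers of the symplectic cone. This was later extended to rational surfaces with Euler number at most 12. We prove it for every closed symplectic four-manifold with $b^+=1$, together with its analogue for embeddings of any number of balls. It follows that small balls in these manifolds behave like points, and that packing stability holds for families, with a sharp range in $\mathbb{CP}^2$. We also show that the spaces of nine balls in $\mathbb{CP}^2$ have infinitely many homotopy types.

## 1. Introduction

Throughout, $M$ is a closed connected four-manifold and $K$ is its canonical class. We identify $H_2$ with $H^2$ and ignore torsion. A *$J$-curve* is a simple $J$-holomorphic curve with closed connected domain. It may be singular and of any genus. For a class $A$ we define the even integer
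$$\operatorname{cod}A=K\cdot A-A^2 .$$
A map is *$k$-connected* if it is bijective on $\pi_j$ for $j<k$ and surjective on $\pi_k$. The group $\mathrm{Symp}_h$ consists of the symplectomorphisms acting trivially on homology.

For $c=(c_1,\dots,c_n)$ with all $c_i>0$, let $\mathrm{Emb}(c)$ be the space of symplectic embeddings of $n$ disjoint closed balls of capacities $c_i$ into $(M,\omega)$. Let $\mathrm{Emb}(0)=\mathrm{Fr}_n(M)$ be the space of symplectic frames at $n$ distinct points. Restriction to $c=0$ means taking derivatives at the centres.

### Previously known results

* Pinsonnault [Pi], extending [LP], proved stability for one-point blow-ups of rational ruled surfaces.
* The strongest general result is due to Anjos, Li, Li and Pinsonnault [ALLP]. For rational surfaces with $\chi\le12$, the homotopy groups of $\mathrm{Symp}$ are constant on chambers cut out by classes of negative spheres. They deduce stability of $\mathrm{Emb}(c)$ when $\chi(M)+n\le12$.
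* Outside this range there are results for minimal ruled surfaces [Mc], for $\pi_0$ on rational surfaces with $K\cdot[\omega]<0$ [LLW], and partial results for blow-ups of irrational ruled surfaces [BL].
* Anjos, Kędra and Pinsonnault determined the spaces of at most four balls in $\mathbb{CP}^2$ [AKP1]. In 2026 they proved that $\mathrm{Emb}(c)\simeq\mathrm{Fr}_n(\mathbb{CP}^2)$ when $\sum c_i<1$, where lines have area 1 [AKP2]. Their Question 1 asks whether small balls behave like points in a general $M$. Their Question 2 asks whether $\mathrm{Emb}(c)$ can take infinitely many homotopy types.

### New results

Let $\mathcal D$ be a path component of the space of all symplectic forms on $M$. Let $\mathcal N$ be the set of classes of negative square that are represented by a $J$-curve, for some $J$ tamed by a form in $\mathcal D$.

**Theorem 1.** *Let $b^+(M)=1$. The walls $A^\perp$, $A\in\mathcal N$, are locally finite in the cone $\{u^2>0\}$. For $\omega,\omega'\in\mathcal D$ put*
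$$d=\min\{\operatorname{cod}A: A\in\mathcal N,\ \text{exactly one of }\omega(A),\omega'(A)\text{ is positive}\},$$
*with $\min\emptyset=\infty$. Then $d\geq 2$, and there are a space $Y$ and $(d-1)$-connected maps*
$$B\mathrm{Symp}_h(M,\omega)\longleftarrow Y\longrightarrow B\mathrm{Symp}_h(M,\omega').$$
*In particular, the two groups have the same $\pi_j$ for $j\le d-3$, and they are weakly equivalent if $d=\infty$.*

*The same holds for the full symplectomorphism groups if $[\omega]$ and $[\omega']$ have the same stabilizer in $\mathrm{Diff}(M)$. If $M$ is rational and $K$ pairs negatively with both forms, then only classes of embedded spheres occur in the definition of $d$.*

For the manifolds of [Pi], in the notation used there, the walls are $\mu\in\mathbb Z$ and $\mu-c\in\mathbb Z$. An embedded sphere of square $-m$ has $\operatorname{cod}=2m-2$, so for $\chi\le12$ we recover the range of degrees in [ALLP].

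Now let $\widetilde M$ be the $n$-fold blow-up of $M$, with exceptional spheres $E_i$ and canonical class $\widetilde K$. Put $u=[\omega]$ and $u_c=u-\sum c_iE_i$.

**Theorem 2.** *Let $b^+(M)=1$, let $c\le c'$ (allowing $c=0$), and suppose $\sum c_i'^2<u^2$. Let $d$ be the minimum of $\operatorname{cod}\widetilde A$ over the integral classes $\widetilde A=A-\sum m_iE_i$ with*
$$m_i\ge0,\qquad \widetilde A^2+\widetilde K\cdot\widetilde A\ge-2,\qquad u_c\cdot\widetilde A>0\ge u_{c'}\cdot\widetilde A. \tag{1}$$
*If $d>0$, then the restriction map $\mathrm{Emb}(c')\to\mathrm{Emb}(c)$ is $(d-1)$-connected.*

**Theorem 3.** *For every $(M,\omega)$ with $b^+=1$ there are constants $\varepsilon,a,b>0$, independent of $n$, such that the map $\mathrm{Emb}(c)\to\mathrm{Fr}_n(M)$ has the following properties.*

*(a) If $\sum c_i<\varepsilon$, it is a weak equivalence.*

*(b) If the volume condition $\sum c_i^2<u^2$ holds, it is $j$-connected for all $0\le j\le a/\max c_i-b$.*

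*(c) Let $M=\mathbb{CP}^2$ and $\sum c_i^2<1\le\sum c_i$. Let $k$ be the least number of balls whose capacities sum to at least 1. If $k\ge5$, the map is $(2k-5)$-connected and is not $(2k-4)$-connected.*

By [AKP1, §2.2], the same statements hold for the map from unparametrized balls to the configuration space. Thus (a) answers Question 1 of [AKP2] whenever $b^+=1$. Part (b) extends Biran's packing stability [Bi] to families. As an example of (c), 99 balls of capacity $1/10$ fill 99% of $\mathbb{CP}^2$, and for them the map is exactly 15-connected.

The last theorem answers Question 2 of [AKP2].

**Theorem 4.** *For $M=\mathbb{CP}^2$ and $n=9$, the spaces $\mathrm{Emb}(c)$ have infinitely many homotopy types.*

### Method and credit

We follow McDuff's strategy [Mc] of comparing spaces of almost complex structures. In place of inflation we use a Nakai–Moishezon criterion for arbitrary tamed $J$ (Proposition 6).

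Such a criterion was asked for by Li and Zhang [LZ], and was proved by Zhang [Zh] for rational surfaces with $\chi\le12$. A general criterion of this type is stated in the preprint [WWZ], which builds on the potential theory of [TWZZ]. I therefore do not claim the statement of Proposition 6 as new. Section 3 gives a short proof that is independent of those papers.

## 2. Standard facts

**(F1) Local structure** [MS, Appendix E]. A $J$-curve is embedded off a finite set and is locally polynomial in $C^1$ charts. Hence its area in any ball of radius $r$ is $O(r^2)$. Distinct curves intersect positively. A curve of genus $g$ in class $A$ satisfies $A^2+K\cdot A\ge2g-2$, with equality exactly when it is embedded.

**(F2) Transversality** [MS, Wen]. A curve of genus $g$ in class $A$ has index $2g-2-2K\cdot A$, which is at most $-\operatorname{cod}A$ by (F1). Take a compact $j$-parameter family $J_x$ and an open set, which may depend on $x$. After an arbitrarily small perturbation supported in this set, every collection of distinct $J_x$-curves that each meet it has total index at least $-j$. In particular, each such curve has $\operatorname{cod}\le j$.

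**(F3) Existence of curves.** Let $b^+=1$, let $J$ be tamed, and let $e$ be an integral class with $e^2-K\cdot e\ge b_1(M)$. Then $e$ or $K-e$ is a sum, possibly empty, of classes of $J$-curves. This follows from wall crossing, Taubes's theorem SW = Gr, and Gromov compactness. See [LL, Lemmas 2.3 and 3.3, and §2.3], and [Zh, §2.1] for tamed $J$.

**(F4) Exceptional classes** [MS; LL, Lemma 3.5]. The class of a symplectic $(-1)$-sphere is represented by a stable $J$-sphere for every $J$ tamed by a form in the same component $\mathcal D$. So it has positive area for all forms in $\mathcal D$. Distinct exceptional classes intersect nonnegatively, and pairwise orthogonal ones have disjoint symplectic representatives.

**(F5) Microfibrations** [We, Lemma 2.2]. A Serre microfibration with nonempty weakly contractible fibres is a Serre fibration, hence a weak equivalence. The projection of an open subset of a product onto its image in either factor is a microfibration.

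**Lemma 5.** *Let $b^+=1$, let $L\subset\{u^2>0\}$ be compact, and let $R\geq 0$. Only finitely many integral classes $A$ with $A^2+K\cdot A\ge-2$ satisfy $|u\cdot A|\le R$ for some $u\in L$.*

*Proof.* The quadratic form $2(u\cdot A)^2/u^2-A^2$ is positive definite, uniformly for $u\in L$. On the classes in question it is at most $2R^2/u^2+K\cdot A+2$. So these classes form a bounded set. ∎

## 3. The tame cone

**Proposition 6.** *Let $b^+(M)=1$ and let $J$ be tamed by $\omega$. A class $u$ contains a closed form taming $J$ if and only if $u^2>0$, $u\cdot[\omega]>0$, and $u\cdot C>0$ for every $J$-curve $C$ with $C^2<0$.*

Fix a Hermitian metric, and let $P\to M$ be the bundle of complex tangent lines. A 2-form $\beta$ defines a function on $P$ by $\beta(\eta)=\beta(v,Jv)$, where $v\in\eta$ is a unit vector.

A *positive cycle* is a finite Borel measure $\mu\ge0$ on $P$ such that $\int d\alpha\,d\mu=0$ for all 1-forms $\alpha$. It has a class $[\mu]\in H_2(M;\mathbb R)$. A $J$-curve $C$ gives a positive cycle $\mu_C$, namely its area measure placed on its tangent lines.

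**Lemma 7.** *Let $C$ be a $J$-curve. For small $r>0$ there are closed 2-forms $\tau_r$, Poincaré dual to $C$ and supported within distance $r$ of $C$, such that*
$$\tau_r(\eta)\ge-b_0\quad\text{for all }\eta\in P. \tag{2}$$
*Moreover, let $(z,w)\in\mathbb R^2\times\mathbb R^2$ be a chart at an embedded point in which $C=\{w=0\}$, and let $Q$ be a compact subset of the chart. Then*
$$\tau_r(\eta)\ge\kappa r^{-2}\|dw|_\eta\|^2-b'\quad\text{over }Q\cap\{|w|\le\kappa r\}. \tag{3}$$
*The constants $b_0,b',\kappa>0$ do not depend on $r$.*

*Proof.* Give $TM$ a metric connection. The Mathai–Quillen Thom form [MQ] is $e^{-|v|^2/2}$ times a polynomial in the vertical coframe and the curvature. Pull it back by $v\mapsto v/\sqrt{1-|v|^2}$, extend it by zero, and then pull back by $v\mapsto v/r$. This gives a Thom form $\Theta_r$ supported in $\{|v|\le r\}$.

Radial maps preserve the horizontal distribution, and curvature is a horizontal 2-form. So $\Theta_r$ has components of vertical degree 4, 2 and 0 only. The first is $r^{-4}\varrho(|v|/r)\,\mathrm{vol}$, with $\varrho>0$ on $[0,1)$. The other two are $O(r^{-2})$.

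Put $s(x,y)=\exp_x^{-1}y$ and $\Psi_r=s^*\Theta_r$. This is a Thom form of the diagonal in $M\times M$. Integrating it over $x\in C$ gives a closed form $\tau_r$ with the required class and support.

Let $\operatorname{dist}(x,y)\le r$, and let $\xi\subset T_xM$ and $\eta\subset T_yM$ be complex lines. Choose unitary maps $\Pi:T_yM\to T_xM$, smooth in $(x,y)$ and equal to the identity on the diagonal. On $\xi\oplus\eta$ we have
$$\nabla s=L+O(r),\qquad L(v,v')=\Pi v'-v.$$
For unit vectors $v\in\xi$ and $v'\in\eta$, define $\sigma\in[0,1]$ by $\sigma^2=1-|\langle v,\Pi v'\rangle|$, using the Hermitian product.

The map $L$ is complex linear, with real singular values $\sigma,\sigma,\sqrt{2-\sigma^2},\sqrt{2-\sigma^2}$. So $\det L\ge\sigma^2$, and the $3\times3$ minors of $L$ are $O(\sigma)$. Hence
$$\det(\nabla s|_{\xi\oplus\eta})\ge\sigma^2-O(r\sigma+r^2)\ge\tfrac12\sigma^2-O(r^2),$$
and therefore
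$$\Psi_r(\xi\times\eta)\ge\tfrac12r^{-4}\varrho(|s|/r)\,\sigma^2-O(r^{-2}).$$

Take $\xi=T_xC$ and integrate over $C\cap B(y,r)$, which has area $O(r^2)$. This proves (2).

Now let $y\in Q$ with $|w(y)|\le\kappa r$, where $\kappa$ is small. Then $C\cap B(y,r/2)$ has area at least a fixed multiple of $r^2$. Since $dw$ vanishes on $T_xC$, we have $\|dw|_\eta\|=O(\sigma+r)$ for every $x$ in this set. The same integration now gives (3), after decreasing $\kappa$. ∎

The next lemma is an almost complex version of the first step in Siu's decomposition of a positive current.

**Lemma 8.** *Let $\mu$ be a positive cycle and $C$ a $J$-curve. Then $\mu=\lambda\mu_C+\mu'$, where $\lambda\ge0$ and $\mu'$ is a positive cycle with $[\mu']\cdot C\ge0$.*

*Proof.* Let $\nu$ be the part of $\mu$ lying over $C$. We first show that $\nu=\lambda\mu_C$. Let $\chi$ be a cutoff supported in the unit ball and equal to 1 near 0.

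*There is no mass over a point.* Take coordinates $x_j$ centred at $p$, and test $\mu$ on $d(\chi(x/\epsilon)x_j\,dx_k)$. The term containing $d\chi$ is uniformly bounded and supported in $0<|x|\le\epsilon$, so its integral tends to 0. Hence the part of $\mu$ over $p$ annihilates every $dx_j\wedge dx_k$. It then annihilates the Hermitian form, so it is zero.

*The measure $\nu$ is carried by the tangent lines of $C$.* Take a product chart $(z,w)$ as in Lemma 7, and write $\chi_\epsilon=\chi(w/\epsilon)$. Test $\mu$ on $d(\varphi\chi_\epsilon w_1dw_2)$, where $\varphi\ge0$ has compact support in the chart. The same argument gives $\int\varphi\,dw_1\wedge dw_2\,d\nu=0$. At points of $C$, the form $dw_1\wedge dw_2$ has a fixed sign on complex lines and vanishes only on $TC$. This proves the claim, and we may regard $\nu$ as a measure on $C$.

*The density of $\nu$ is constant.* The number $\int\tau_r\,d\mu=[\mu]\cdot C$ does not depend on $r$. So (2) and (3), with $\epsilon=\kappa r$, give
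$$\int_{Q\cap\{|w|\le\epsilon\}}\|dw|_\eta\|^2\,d\mu=O(\epsilon^2).$$
Let $\alpha$ be a compactly supported 1-form in the variable $z$. By Cauchy–Schwarz,
$$\Big|\int d\chi_\epsilon\wedge\alpha\,d\mu\Big|\le O(\epsilon^{-1})\cdot O(\epsilon)\cdot\mu\{0<|w|\le\epsilon\}^{1/2}\longrightarrow0.$$
Testing $\mu$ on $d(\chi_\epsilon\alpha)$ therefore gives $\int d\alpha\,d\nu=0$. So $\nu$ is locally a constant multiple of area. The embedded part of $C$ is connected and has finite complement, so $\nu=\lambda\mu_C$.

Thus $\mu'=\mu-\nu$ is a positive cycle with no mass over $C$. By (2),
$$[\mu']\cdot C=\int\tau_r\,d\mu'\ge-b_0\,\mu'\{\operatorname{dist}(\cdot,C)\le r\}\longrightarrow0.\qquad∎$$

*Proof of Proposition 6.* The conditions are necessary because taming forms are positive on curves and form a convex set.

For the converse we use Sullivan's duality [Su]. Suppose that $u$ contains no taming form. Then the closed forms in class $u$ give an affine subspace of $C^0(P)$ that misses the open cone of positive functions. By Hahn–Banach there is a nonzero positive cycle $\mu$ with $u\cdot[\mu]\le0$.

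The set $\{[\mu]:\int\omega\,d\mu=1\}$ of classes of normalized positive cycles is compact and convex. So it has an extreme point $q$ with $u\cdot q\le0$.

Suppose that $q\cdot C<0$ for some $J$-curve $C$. In Lemma 8 we must then have $\lambda>0$ and $C^2<0$. Extremality gives $q=[C]/\omega(C)$, so $u\cdot q>0$. This is a contradiction.

Hence $q\cdot C\ge0$ for all $J$-curves. Every rational class in the open cone $\mathcal P=\{e:e^2>0,\ e\cdot[\omega]>0\}$ has a positive integral multiple $e$ with $e^2-K\cdot e\ge b_1(M)$ and $\omega(K-e)<0$. By (F3), $e$ is a sum of classes of curves, so $q\cdot e\ge0$. Thus $q$ is nonnegative on $\mathcal P$. Since $\mathcal P$ is open and $q\neq0$, it is positive on $\mathcal P$. This contradicts $u\in\mathcal P$. ∎

## 4. Proof of Theorem 1

Local finiteness follows from (F1) and Lemma 5.

If $A\in\mathcal N$ and $\operatorname{cod}A\le0$, then $2g-2\le A^2+K\cdot A\le2A^2\le-2$. So $A$ is an exceptional class, and by (F4) it has positive area for all forms in $\mathcal D$. This gives $d\ge2$.

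Let $u=[\omega]$ and $u'=[\omega']$, and let $\Omega_u$ be the space of forms in $\mathcal D$ of class $u$. Let $\mathcal A$ and $\mathcal A_u$ be the open sets of almost complex structures tamed by some form in $\mathcal D$ and in $\Omega_u$, respectively. By convexity, every closed form taming some $J\in\mathcal A$ lies in $\mathcal D$. Applying (F5) to the spaces of taming pairs gives
$$\mathcal D\simeq\mathcal A,\qquad\Omega_u\simeq\mathcal A_u,$$
through maps that commute with diffeomorphisms. Proposition 6 says that
$$\mathcal A_u=\{J\in\mathcal A: u\cdot C>0\text{ for all $J$-curves with }C^2<0\}. \tag{4}$$

By (F2), the only negative curves in a generic path in $\mathcal A$ are exceptional spheres. By (4), such a path lies in $\mathcal A_u$. Hence $\mathcal A_u$ and $\Omega_u$ are path connected.

Let $\mathcal G$ be the group of diffeomorphisms that preserve $\mathcal D$ and act trivially on homology. By Moser's theorem it acts transitively on $\Omega_u$, with local sections and with stabilizer $\mathrm{Symp}_h(M,\omega)$. So the homotopy orbit space satisfies
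$$(\mathcal A_u)_{h\mathcal G}\simeq B\mathrm{Symp}_h(M,\omega),$$
and likewise for $u'$.

Now take a map $(D^j,\partial D^j)\to(\mathcal A_u,\mathcal A_u\cap\mathcal A_{u'})$ with $j<d$. Both sets are open, so a small perturbation does not change its homotopy class. By (F2), we may assume that every curve in the family has $\operatorname{cod}<d$. Each negative curve has positive $u$-area, so by the definition of $d$ it has positive $u'$-area. By (4), the whole family lies in $\mathcal A_{u'}$.

Thus $\mathcal A_u\cap\mathcal A_{u'}\to\mathcal A_u$ is $(d-1)$-connected, and by symmetry so is the inclusion into $\mathcal A_{u'}$. Take $Y=(\mathcal A_u\cap\mathcal A_{u'})_{h\mathcal G}$. For the full groups, let $\mathcal G$ consist instead of all diffeomorphisms preserving $\mathcal D$ and $u$.

Finally, let $M$ be rational with $K\cdot u<0$ and $K\cdot u'<0$, and let $A$ occur in the definition of $d$. Some class $v$ on the segment from $u$ to $u'$ has $v\cdot A=0$. Choose $J\in\mathcal A_u\cap\mathcal A_{u'}$, which is then tamed by a form in class $v$.

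If $A^2+K\cdot A\ge0$, then (F3) with $e=-A$ shows that $-A$ or $K+A$ is a sum of classes of $J$-curves. This is impossible, because $A\neq0$, $v\cdot A=0$ and $v\cdot(K+A)<0$. So $A^2+K\cdot A=-2$, and every curve in class $A$ is an embedded sphere. ∎

## 5. A model for the space of packings

This section gives a family version of the blow-up correspondence of McDuff and Polterovich [MP]. It does not use $b^+=1$.

Fix a point $\mathbf f\in\mathrm{Fr}_n(M)$, based at $p_1,\dots,p_n$. The group $\mathrm{Symp}(M,\omega)$ acts transitively on $\mathrm{Fr}_n(M)$ with local sections. So $\mathrm{Emb}(c)\to\mathrm{Fr}_n(M)$ is a fibre bundle. Call its fibre $\mathrm{Emb}_{\mathbf f}(c)$.

Identify disjoint neighbourhoods of the $p_i$ smoothly with $\mathbb C^2$, so that $\mathbf f$ is the standard frame and $\omega=\omega_0$ near the origins. The union $B_c$ of the standard balls of capacities $c_i$ is now a subset of $M$, and $B_0=\{p_1,\dots,p_n\}$. Spaces defined by a condition holding *near* a compact set carry the direct limit topology, so a compact family satisfies the condition on a single neighbourhood.

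If $J=J_0$ near $B_0$, then $J$ lifts to a structure $\tilde J$ on the complex blow-up $\widetilde M$. For $c>0$, let $\mathcal A(c)$ be the set of such $J$ for which $\tilde J$ is tamed by a closed form in class $u_c$. Let $\mathcal J$ be the weakly contractible space of $\omega$-tame structures equal to $J_0$ near $B_0$. Put
$$\mathcal J(c)=\mathcal J\cap\mathcal A(c),\qquad\mathcal J(0)=\mathcal J.$$

**Proposition 9.** *There is a zigzag of weak equivalences $\mathrm{Emb}_{\mathbf f}(c)\simeq\mathcal J(c)$, under which restriction maps correspond to inclusions.*

*Proof.* Let $S_c$ be the space of symplectic forms in class $u$ that equal $\omega_0$ near $B_c$. Let $\bar S_c$ be the larger space of those that equal $\omega_0$ at all points of $B_c$.

In Moser's argument we always choose primitives that agree, on fixed balls about the $p_i$, with the radial primitive given by the Poincaré lemma. The resulting diffeomorphisms have trivial 1-jet at $B_0$ for forms in $\bar S_0$. For forms in $S_0$ they are the identity near $B_0$.

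**Step 1: $\mathrm{Emb}_{\mathbf f}(c)$ is the homotopy fibre of $S_c\to S_0$ over $\omega$.**

For $\tau\in\bar S_c$, the radial primitive $\alpha$ of $\tau-\omega_0$ is $O(\operatorname{dist}(\cdot,B_c)^2)$. Let $\chi_\epsilon$ be a cutoff of width $\epsilon$ that equals 1 near $B_c$. Then $d(\chi_\epsilon\alpha)=O(\epsilon)$. For small $\epsilon$, the homotopy $\tau-s\,d(\chi_\epsilon\alpha)$, $0\le s\le1$, moves a given compact family into $S_c$, and members of $S_c$ stay in $S_c$. So $S_c\to\bar S_c$ is a weak equivalence.

Let $I_c$ be the space of smooth embeddings $B_c\to M$ with the same 1-jet at the centres as the inclusion. It is weakly contractible, by shrinking the balls. Put
$$Y_c=\{(\tau,\phi)\in\bar S_0\times I_c:\phi^*\tau=\omega_0\}.$$
The identity component of the group of diffeomorphisms with trivial 1-jet at $B_0$ acts on $Y_c$. It acts with local sections on $\bar S_0$ by Moser's argument, and on $I_c$ by isotopy extension. So both projections of $Y_c$ are locally trivial.

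The fibre over the inclusion is $\bar S_c$, so $\bar S_c\simeq Y_c$. The fibre over $\omega$ is $\mathrm{Emb}_{\mathbf f}(c)$. This proves Step 1.

**Step 2: radial forms.**

Put $t=\pi|z|^2$ and $\ell=\log t$, and let $\theta=-\frac1{4\pi}d\ell\circ J_0$. Then $\omega_0=d(t\theta)$, and $d\theta$ is the pullback of the Fubini–Study form of area 1 on $\mathbb{CP}^1$. On complex lines $\eta$ we have
$$d\theta(\eta)\ge0,\qquad(d\ell\wedge\theta)(\eta)=\tfrac1{4\pi}\|d\ell|_\eta\|^2.$$
If $h>0$ and $h'>0$, the form $\omega_h=d(h(t)\theta)$ tames $J_0$. If $h=t/s^2$ near 0, it extends over the origin as $s^{-2}\omega_0$. If $h=c_i+t$ near 0, it extends to a Kähler form on the blow-up, giving $E_i$ area $c_i$.

For $c>0$ and $0<s\le1$, let $\mathcal A^s(c)$ be the space of $J$ that equal $J_0$ near $sB_c$ and are tamed by a closed form in class $u$ equal to $s^{-2}\omega_0$ near $sB_c$. Changing the function $h$ inside the standard region shows that
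$$\mathcal A^1(c)\subset\mathcal A^s(c)\subset\mathcal A(c).$$
It also shows that each $J\in\mathcal A^s(c)$ is tamed by a form in $S_0$.

**Step 3: every compact family in $\mathcal A(c)$ lies in some $\mathcal A^s(c)$.**

Let $\tau$ tame $\tilde J$ and have class $u_c$. We first make $\tau$ equal to $\kappa=c_i\,d\theta+\omega_0$ near $E_i$.

On the blow-up $N$ of a small closed ball where $J=J_0$, write $\tau-\kappa=d\gamma$. Fix a cutoff $\psi$ supported in the interior of $N$ and equal to 1 near $E_i$. For large $L$, choose $\chi(\ell)\in[0,1]$ equal to 1 for $\ell\le-2L$ and to 0 for $\ell\ge-L$, with $|\chi'|\le2/L$. Put
$$g(\ell)=\Lambda\int_{-\infty}^\ell\chi'^2,\qquad\tau'=\tau-d(\chi\gamma)+d(\psi g\theta).$$
Then $\tau'=\kappa$ near $E_i$. Where $\ell\le-L$,
$$\tau'=(1-\chi)\tau+\chi\kappa-\chi'\,d\ell\wedge\gamma+\Lambda\chi'^2\,d\ell\wedge\theta+g\,d\theta .$$
On a complex line $\eta$ this is at least $m-m'y+\Lambda y^2/4\pi$, where $y=|\chi'|\,\|d\ell|_\eta\|$ and the constants $m,m'>0$ do not depend on $L$ or $\Lambda$. Fix $\Lambda$ so that this expression is positive for all $y$.

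Where $\ell\ge-L$, we have $\tau'=\tau+g(\infty)\,d(\psi\theta)$. Here $d(\psi\theta)$ is a fixed smooth form and $g(\infty)\le4\Lambda/L$. So $\tau'$ tames $\tilde J$ when $L$ is large.

For every sufficiently small $s$, we can now replace $h=c_i+t$, inside the region where $\tau'=\kappa$, by an increasing function equal to $t/s^2$ near $[0,s^2c_i]$. This shows that $J\in\mathcal A^s(c)$. Taming is an open condition, so finitely many forms $\tau'$ serve a compact family, and a single $s$ works for all of them.

**Step 4: $\mathcal A^1(c)\to\mathcal A(c)$ is a weak equivalence.**

Take a compact family in $\mathcal A(c)$, and choose $\delta$ so that it lies in $\mathcal A^\delta(c)$. Choose a radial isotopy $\Phi_s$, $\delta\le s\le1$, compactly supported in the charts, with $\Phi_1=\mathrm{id}$ and $\Phi_s(z)=sz$ near $B_c$. It lifts to $\widetilde M$, so $\Phi_s^*$ preserves $\mathcal A(c)$.

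Also $\Phi_s^*\mathcal A^s(c)\subset\mathcal A^1(c)$. So this homotopy moves the family into $\mathcal A^1(c)$. By Step 2, members of $\mathcal A^1(c)$ stay in $\mathcal A^1(c)$ throughout.

**Step 5: conclusion.**

Define
$$X_c=\{(\tau,J):\tau\in S_c\text{ tames }J,\ J=J_0\text{ near }B_c\},$$
$$W_c=\{(\tau,J)\in X_0:J\in\mathcal A(c)\},\qquad W_0=X_0.$$
By (F5), the projections $X_c\to S_c$, $X_c\to\mathcal A^1(c)$ and $W_c\to\mathcal A(c)$ are weak equivalences. The last one is surjective by Steps 2 and 3.

By Step 4, the inclusion $X_c\to W_c$ is therefore a weak equivalence over $S_0$. By Moser's argument, $W_c\to S_0$ is a Serre fibration, and its fibre over $\omega$ is $\mathcal J(c)$. Now apply Step 1. All maps in the zigzag commute with decreasing $c$. ∎

## 6. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* For $J\in\mathcal J$, the lift $\tilde J$ is tamed by a form in class $u_\epsilon$ for small $\epsilon$, by Step 2 above. The class $u_{c'}$ lies in the same component of the positive cone. So Proposition 6 gives
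$$\mathcal J(c')=\{J\in\mathcal J:u_{c'}\cdot C>0\text{ for all $\tilde J$-curves }C\}. \tag{5}$$

Take a map $(D^j,\partial D^j)\to(\mathcal J(c),\mathcal J(c'))$ with $j<d$. Every $\tilde J$-curve $C$ other than the $E_i$ leaves a fixed small standard neighbourhood of $\bigcup E_i$. By (F2), after a perturbation outside this neighbourhood, all such curves have $\operatorname{cod}C<d$.

Each of them satisfies $C\cdot E_i\ge0$, the adjunction inequality, and $u_c\cdot C>0$. By the definition of $d$, we get $u_{c'}\cdot C>0$. By (5), the family lies in $\mathcal J(c')$.

So $\mathcal J(c')\to\mathcal J(c)$ is $(d-1)$-connected. By Proposition 9 the restriction map is $(d-1)$-connected on fibres over $\mathrm{Fr}_n(M)$, hence on total spaces. ∎

*Proof of Theorem 3(a) and (b).* Apply Theorem 2 to the pair $0\le c$. Let $\widetilde A$ satisfy (1), and put $\alpha=u\cdot A$. Then
$$0<\alpha\le\sum m_ic_i,\qquad0\le\sum m_i(m_i-1)\le A^2+K\cdot A+2. \tag{6}$$
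By Lemma 5, $\alpha\ge a$ for a constant $a>0$ depending only on $(M,\omega)$.

Let $A'$ and $K'$ be the components of $A$ and $K$ in the negative definite space $u^\perp$, where we write $|x|^2=-x^2$. Put $\kappa=|K\cdot u|/u^2$ and $\kappa'=|K'|^2/4$. Then
$$A^2=\alpha^2/u^2-|A'|^2,\qquad|K\cdot A|\le\kappa\alpha+|A'|^2+\kappa'.$$

(a) By (6), $m_i(m_i-1)\le\alpha^2/u^2+\kappa\alpha+\kappa'+2$. Since $\alpha\ge a$, this gives $m_i\le R\alpha$ for a constant $R=R(M,\omega)$. Then (6) forces $R\sum c_i\ge1$. So if $\sum c_i<\varepsilon=\min(1/R,\sqrt{u^2})$, no class satisfies (1), and $d=\infty$.

(b) Cauchy–Schwarz and the volume condition give $\sum m_i^2>\alpha^2/u^2$. Also $\sum m_i\ge\alpha/\max c_i$. Hence
$$\operatorname{cod}\widetilde A=K\cdot A-A^2+\sum m_i^2+\sum m_i\ \ge\ \alpha\Big(\frac1{\max c_i}-\kappa\Big)-\kappa'.$$
Take $b=a\kappa+\kappa'+1$. If $0\le j\le a/\max c_i-b$, then the bracket is positive and $d-1\ge j$. ∎

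*Proof of Theorem 3(c).* Order the capacities decreasingly, and write $A=eH$ with $e\ge1$. By (6), $\sum m_i(m_i-1)\le(e-1)(e-2)$. So $m_i\le e$, and $m_i\le1$ if $e\le2$.

If $\sum m_i\le e(k-1)$, then $\sum m_ic_i\le e(c_1+\dots+c_{k-1})<e$, contrary to (6). So $\sum m_i\ge e(k-1)+1$. We estimate
$$\operatorname{cod}\widetilde A=\sum m_i^2-e^2+\sum m_i-3e$$
in three cases.

* If $e=1$, it is at least $2k-4$.
* If $e=2$, it is at least $4k-12\ge2k-4$.
* If $e\ge3$, then $\sum m_i^2\ge e^2+1$, so it is at least $e(k-4)+2\ge2k-5$. Being even, it is at least $2k-4$.

So $d\ge2k-4$, and the map is $(2k-5)$-connected.

For sharpness, recall that any two points lie on a unique $J$-line, which depends continuously on $J$ [Gr]. Define $f:\mathcal J\to(\mathbb{CP}^1)^{k-1}$ by recording the tangents at $p_1$ of the $J$-lines joining $p_1$ to $p_2,\dots,p_k$. Tangent $J$-lines coincide. So $f(J)$ lies in the diagonal $\Delta\cong\mathbb{CP}^1$ exactly when $p_1,\dots,p_k$ are collinear.

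This cannot happen for $J\in\mathcal J(c)$, because $c_1+\dots+c_k\ge1$. Intersection with $\Delta$ therefore defines a homomorphism
$$\pi_{2k-4}(\mathcal J,\mathcal J(c))\to\mathbb Z .$$

In the standard plane, take $n$ distinct points of which the first $k$ are collinear. Moving points $3,\dots,k$ off the line gives configurations $q_x$, $x\in D^{2k-4}$. Their tangent map meets $\Delta$ once, transversally.

Choose a family of symplectomorphisms $\psi_x$ taking $\mathbf f$ to unitary frames at $q_x$. After a $C^1$-small change near the $p_i$, each $\psi_x$ is holomorphic there. Then the pullbacks $J_x$ of the standard complex structure lie in $\mathcal J$.

The boundary of the disc has dimension $2k-5<d$. So after a small perturbation it lies in $\mathcal J(c)$, as in the proof of Theorem 2. This disc has intersection number $\pm1$ with $\Delta$. Hence
$$\pi_{2k-5}\mathrm{Emb}_{\mathbf f}(c)\cong\pi_{2k-4}(\mathcal J,\mathcal J(c))\ne0,$$
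and the map is not $(2k-4)$-connected. ∎

## 7. Proof of Theorem 4

In this section $H_*$ of a function space has coefficients in $\mathbb Z/2$. Fix a blow-up $(X,\omega)$ of $\mathbb{CP}^2$ at nine balls of total capacity less than 1. Put $G=\mathrm{Symp}_h(X,\omega)$ and $F=-K$, so that $F^2=0$. We will blow $X$ down in infinitely many ways.

A *root* is a class $\beta$ with $\beta^2=-2$ and $F\cdot\beta=0$. We use two known facts.

* Every root of positive area is represented by an embedded symplectic sphere [DLW, Proposition 5.16], and $G$ acts transitively on the spheres in that class [BLW].
* The set $Z_\beta$ of $\omega$-tame structures with a $\beta$-sphere is a submanifold of codimension 2, and the Thom isomorphism applies to such submanifolds. See [Ee] and [AKP2, §4].

Let $\mathbf E$ be an ordered set of nine pairwise orthogonal exceptional classes. Represent it by a union $\Sigma$ of disjoint symplectic spheres. Blowing down $\Sigma$ and rescaling gives nine balls in $\mathbb{CP}^2$, with capacities $c(\mathbf E)$.

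Let $U_{\mathbf E}$ be the connected open set of tame $J$ for which all nine classes have embedded $J$-spheres. By [LP] (see [AKP1, §2.1]) there are homotopy fibrations
$$\mathrm{Symp}(X,\Sigma)\to G\to U_{\mathbf E},\qquad\mathrm{Symp}(X,\Sigma)\to\mathrm{PU}(3)\to\Im\mathrm{Emb}(c(\mathbf E)). \tag{7}$$
Here $\Im\mathrm{Emb}$ is the space of unparametrized balls. The map $\mathrm{Emb}\to\Im\mathrm{Emb}$ has homotopy fibre $\mathrm U(2)^9$.

**Lemma 10.** *Let $S$ be a finite set of roots of positive area, each pairing negatively with some member of $\mathbf E$. Then $|S|\le\dim H_1(U_{\mathbf E})<\infty$.*

*Proof.* Choose $a$ larger than the areas of all classes in $S\cup\mathbf E$. The set $R$ of roots with area in $(0,a]$ is finite by Lemma 5. Let $V$ be the set of tame $J$ that have

* no sphere $C$ of area at most $a$ with $F\cdot C<0$, and
* at most one sphere with class in $R$.

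The first condition is open by Gromov compactness. Suppose that $J$ satisfies it and is a limit of elements of $Z_\beta$, with $\beta\in R$. All components of the limiting stable curve then lie in $F^\perp$, which is negative semidefinite with kernel spanned by $F$. By adjunction, the class of each underlying simple component is a root or a multiple of $F$.

Components of the second kind meet no other component. Since the limit is connected and $\beta^2<0$, all components are roots in $R$. If there is only one underlying simple component, its class is $\beta$. It follows that $V$ is open, and that the sets $Z_\beta\cap V$, $\beta\in R$, are closed in $V$ and disjoint.

The configurations excluded from $V$ have index at most $-4$. So by (F2), $V$ is 2-connected and $H_1(U_{\mathbf E}\cap V)=H_1(U_{\mathbf E})$.

Next, $G$ is connected. Indeed, for the original nine classes, $\Im\mathrm{Emb}$ is equivalent to the simply connected space $\mathrm{Conf}_9(\mathbb{CP}^2)$ by [AKP2]. By (7), $\mathrm{Symp}(X,\Sigma)$ is then connected, and so is $G$.

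The tame structures preserving a given symplectic sphere form a nonempty connected set. By transitivity, each $Z_\beta$ is therefore nonempty and connected. The same holds for $Z_\beta\cap V$, by applying (F2) to points and paths, with perturbations supported away from the $\beta$-sphere.

For $T\subset R$, put $V_T=V\setminus\bigcup_{\beta\in T}Z_\beta$. The Thom isomorphism gives
$$H_1(V_T)\cong H_2(V,V_T)\cong(\mathbb Z/2)^T,$$
and $H_1(V_R)\to H_1(V_S)$ is the projection.

We claim that $V_R\subset U_{\mathbf E}\cap V\subset V_S$. The second inclusion is positivity of intersections. For the first, let $J\in V_R$ and $E\in\mathbf E$. A stable sphere in class $E$ has a component $C$ with $C\cdot E<0$, and hence with $C^2<0$. Since $F\cdot C\ge0$ and $C$ is not a root, adjunction shows that $C$ is an exceptional sphere. By (F4), $[C]=E$.

The first inclusion is surjective on $H_1$, because generic loops avoid every $Z_\beta$. The composite of the two inclusions is also surjective on $H_1$. Hence $|S|\le\dim H_1(U_{\mathbf E})\le|R|$. ∎

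For the original nine classes, $\pi_1\mathrm{Symp}(X,\Sigma)$ is finitely generated, by (7) and because $\pi_2\mathrm{Conf}_9(\mathbb{CP}^2)=\mathbb Z^9$. So $\pi_1G\to\pi_1U_{\mathbf E}$ is surjective with finitely generated kernel. By Lemma 10, the number $r=\dim(\pi_1G\otimes\mathbb Z/2)$ is finite.

For any $\mathbf E$, the fibrations (7) show that $\pi_0\mathrm{Symp}(X,\Sigma)$ is the quotient of $\pi_1U_{\mathbf E}$ by the image of $\pi_1G$. They also show that $\pi_1\mathrm{Emb}(c(\mathbf E))$ maps onto this group with finitely generated kernel. Therefore
$$|S|-r\le\dim H_1\big(\mathrm{Emb}(c(\mathbf E))\big)<\infty. \tag{8}$$

It remains to make $|S|$ large. Let $\rho=H-E_1-E_2-E_3$. The product of the reflections in the roots $\rho$ and $\rho+F$ is
$$w(x)=x+(x\cdot F)\rho+(x\cdot F-x\cdot\rho)F.$$
It is induced by a diffeomorphism and fixes $K$, so it preserves exceptional classes [LL, Lemma 3.5].

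Take $\mathbf E_j=(w^jE_1,\dots,w^jE_9)$. Then $w^jE_9=E_9+j\rho+j^2F$. For $0\le i<2j$, the root $\rho+iF$ has positive area and
$$(\rho+iF)\cdot w^jE_9=i-2j<0.$$
By (8), the dimensions of $H_1(\mathrm{Emb}(c(\mathbf E_j)))$ are finite and at least $2j-r$. So they take infinitely many values. ∎
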